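\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title[Tame automorphisms of the second Weyl algebra]{Recognizing tame automorphisms of the second Weyl algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Shestakov and Umirbaev showed how to recognize the tame automorphisms of a polynomial ring in three variables. We solve the same problem for the second Weyl algebra and for polynomial symplectomorphisms of $\mathbb{A}^4$. Tameness is decidable, and an automorphism fixing a generator $z$ is tame if and only if it induces a tame automorphism over $k[z]$ on the centralizer of $z$. The lift of Nagata's automorphism is wild, and its two nontrivial Nagata components are not even tame coordinates.
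\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We work over an algebraically closed field $k$ of characteristic zero. Let $S=k[u_1,v_1,u_2,v_2]$ be the Poisson algebra with $\{v_i,u_j\}=\delta_{ij}$ and $\{u_1,u_2\}=\{v_1,v_2\}=0$. Reading the same relations as commutators gives the second Weyl algebra. The letter $A$ stands for either of these two algebras, and $\ad f$ denotes the bracket with $f$. Following \cite{BK}, we call an automorphism of $A$ \emph{tame} if it is a composition of elements of $\Sp_4(k)$ and of shears
\[ \exp(\ad F):\quad u_i\mapsto u_i,\quad v_i\mapsto v_i-\partial F/\partial u_i \qquad (F\in k[u_1,u_2]). \]
Otherwise it is \emph{wild}. The image of $u_1$ under a (tame) automorphism is a \emph{(tame) coordinate}.

In rank one all automorphisms are tame \cite{Jung,Dixmier}, and the relations between them are known \cite{ML}. In higher rank the tame groups of the Weyl algebra and of the Poisson algebra are isomorphic \cite{BK}, and symplectomorphisms can be approximated by tame ones as power series \cite{KGEYZ}. The question whether all automorphisms are tame is recorded in \cite{KL} and \cite[\S 2.2]{KGEYZ}. We consider the finer problem of deciding whether a \emph{given} automorphism is tame.

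For $k[x,y,z]$ the following is known.
\begin{enumerate}[(i)]
\item Tame automorphisms can be recognized by an algorithm \cite{SU}.
\item An automorphism fixing $z$ is tame if and only if it is tame over $k[z]$ \cite{SU}.
\item The two nontrivial components of Nagata's automorphism \cite{Nagata} are not tame coordinates \cite{UY}.
\end{enumerate}
The method of \cite{SU} has been adapted to the affine quadric threefold \cite{LV} and recently to characteristic at least $7$ \cite{Kuroda}. These results concern dimension three. Indeed Nagata's automorphism becomes tame when a fourth commuting variable is added \cite{Smith}. We show that (i), (ii) and (iii) nevertheless hold for $A$.

The centralizer $C$ of $u_1$ is generated by $u_1,u_2,v_2$. Let $\Gamma$ be the group of $k[u_1]$-automorphisms of $C$ generated by the maps $v_2\mapsto v_2+f(u_1,u_2)$ and $u_2\mapsto u_2+f(u_1,v_2)$. In \S\ref{sec:applications} we prove:

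\begin{theorem*}[Theorem \ref{thm:stabilizer}]
An automorphism $\phi$ of $A$ with $\phi(u_1)=u_1$ is tame if and only if $\phi|_C\in\Gamma$.
\end{theorem*}

\begin{theorem*}[Theorem \ref{thm:algorithm}]
If $k$ is computable, then there are algorithms which decide whether a coordinate of $A$ is tame and whether an automorphism of $A$ is tame.
\end{theorem*}

Put $\Delta=u_1v_2+u_2^2$. The derivation $\ad\Delta$ is locally nilpotent, and hence so is $\ad\Delta^2$. The automorphism $\sigma=\exp(\ad \Delta^2/2)$ fixes $u_1$ and satisfies
\[ \sigma(u_2)=u_2+u_1\Delta,\qquad \sigma(v_2)=v_2-u_2\Delta-\Delta u_2-u_1\Delta^2. \]
For $A=S$ its restriction to $C$ is Nagata's automorphism.

\begin{theorem*}[Theorem \ref{thm:nagata}]
Neither $\sigma(u_2)$ nor $\sigma(v_2)$ is a tame coordinate. In particular $\sigma$ is wild.
\end{theorem*}

All three results come from one statement about weighted degree functions, which are introduced in \S\ref{sec:frames}. In \S\ref{sec:chains} we show that any two tame systems of generators can be joined by a chain along which the degree of a given coordinate stays small. The proof removes the peaks of a chain one at a time. The analysis at a peak is carried out in \S\ref{sec:descending}. It rests on a classification of the edges of certain Newton polygons, proved in Appendix \ref{sec:edges}.

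Several of the ideas have earlier sources. A space of weighted degree functions was attached to tame polynomial automorphisms by Lamy and Przytycki \cite{LP}. Newton polygons were applied to local nilpotency in two variables by Dixmier \cite{Dixmier} and Rentschler \cite{Rentschler}. Peak reduction goes back to Whitehead's work on free groups. Proposition \ref{prp:interior} is a substitute, for a non-reductive group, for the convexity of the set of destabilizing directions in invariant theory \cite{Kempf}. We do not use the results of \cite{SU}, and we make no claim about rank three or more.

\section{Frames and leading forms}
\label{sec:frames}

\subsection{Degree functions}
A \emph{(tame) frame} is the image of $(u_1,v_1,u_2,v_2)$ under a (tame) automorphism. A \emph{relabelling} is an element of $\Sp_4(k)$ which permutes the variables up to sign.

Let $\fa$ be a frame and $w=(\alpha,\beta)\in(0,2)^2$. Give the members of $\fa$ the weights $\alpha,2-\alpha,\beta,2-\beta$. Let $\nu_{\fa,w}(f)$ be the largest weight of an ordered monomial in the expansion of $f$. We say that $\fa$ \emph{carries} the degree function $\nu_{\fa,w}$. The frame identifies the associated graded algebra with $S$, whose bracket has weight $-2$. Thus every nonzero $f\in A$ has a \emph{leading form} in $S$.

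We have $\nu_{\fa,w}=\nu_{\fb,w'}$ if and only if each member of either frame has degree at most its weight when measured in the other frame. This is a closed condition on $(w,w')$. The Hilbert series of the associated graded algebra determines the four weights up to order. So if $\fa$ and $\fb$ carry the same degree function, we may relabel them such that $w=w'$ and $w$ is \emph{normalized}, meaning
\[ 0<\alpha\leq\beta\leq 1. \]
The two identifications with $S$ then differ by a graded Poisson automorphism $g$, the \emph{transition}. If $f$ has leading form $R$ in $\fa$, then it has leading form $gR$ in $\fb$.

\subsection{Graded automorphisms}
Fix a normalized $w$. Let $G$ be the algebraic group of graded Poisson automorphisms of $S$ and $T$ its diagonal torus. The Lie algebra of $G$ consists of the $\ad f$ with $f$ of weight $2$. A \emph{root} is a monomial $\mu$ of weight $2$ other than $u_1v_1$ and $u_2v_2$. Its \emph{root group} is $\{\exp(c\ad\mu)\mid c\in k\}$.

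Taking linear parts gives $G=L\ltimes U$ with $U$ unipotent and $L$ a Levi subgroup of $\Sp_4$. The roots of $L$ are the quadratic ones, and these exist only if $\alpha=\beta$ or $\beta=1$. The roots of $U$ are
\[ u_1^iu_2^j\quad(i\alpha+j\beta=2,\ i+j\geq 3),\qquad \tau=u_1^mv_2\quad(\text{if }\beta=m\alpha,\ m\geq 2). \]
Every root is a monomial in two commuting variables. Hence every element of $G$ lifts to a tame automorphism of $A$ preserving the degree function.

Define
\[ \lambda(u_1^{a_1}v_1^{b_1}u_2^{a_2}v_2^{b_2})=(a_1-b_1,a_2-b_2). \]
For $\xi\in\mathbb{R}^2$ and a monomial $M$ we write $\pair{\xi}{M}=\pair{\xi}{\lambda(M)}$. This is the rate at which the weight of $M$ changes when $w$ moves in the direction $\xi$. Let $\ini_\xi f$ be the part of $f$ on which $\xi$ is maximal.

Let $G(\xi)$ be generated by $T$ and the root groups with $\pair{\xi}{\mu}\leq0$, and put $L(\xi)=L\cap G(\xi)$ and $U(\xi)=U\cap G(\xi)$. For $g\in G(\xi)$ we have $\ini_\xi(gf)=g^0\ini_\xi f$, where $g^0$ is obtained from $g$ by deleting the factors with $\pair{\xi}{\mu}<0$.

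The roots of $U$ have pairwise non-proportional $\lambda$, so $U$ is the product of its root groups in any order \cite[14.4]{Borel}. Together with the Bruhat decomposition this gives
\begin{equation}\label{eq:bruhat}
L=\bigcup_s L(\xi')\,s\,L(\xi),\qquad U=U(\xi')\,U_0\,U(\xi).
\end{equation}
Here $s$ runs through the relabellings in $L$, and $U_0$ is the product of the root groups of $U$ on whose roots both $\xi$ and $\xi'$ are positive.

\begin{lemma}\label{lem:share}
If the transition from $\fa$ to $\fb$ lies in $G(\xi)$, then $\nu_{\fa,w+t\xi}=\nu_{\fb,w+t\xi}$ for all small $t\geq 0$.
\end{lemma}
\begin{proof}
Expand a member $x$ of one frame in the other. Each monomial $M$ which occurs either has smaller weight than $x$, or has the same weight and $\pair{\xi}{M}\leq\pair{\xi}{x}$.
\end{proof}

\subsection{Newton polygons}
We call $f$ \emph{ad-nilpotent} if $\ad f$ is locally nilpotent. Coordinates are ad-nilpotent. The property passes to leading forms, and from $f\in S$ to $\ini_\xi f$.

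We use three standard facts about a locally nilpotent derivation $\delta$ of a commutative domain \cite[Chapter 1]{Freudenburg}.
\begin{itemize}
\item Every factor of a nonzero element of $\ker\delta$ lies in $\ker\delta$.
\item If $f\mid\delta f$ then $\delta f=0$.
\item If $f\mid\delta f'$ and $f'\mid\delta f$, then $\delta f=0$ or $\delta f'=0$.
\end{itemize}
In $S$ the word ``commute'' always refers to the bracket.

Let $R\in S$ be nonzero and homogeneous of weight $d>0$. Its \emph{polygon} $\Pi(R)$ is the convex hull of the $\lambda(M)$ with $M$ occurring in $R$. It lies in the quadrilateral $D$ with vertices
\[ (d/\alpha,0),\quad(0,d/\beta),\quad(-d/(2-\alpha),0),\quad(0,-d/(2-\beta)), \]
which correspond to $u_1,u_2,v_1,v_2$. A monomial of weight $d$ lies on $\partial D$ precisely when it is a monomial in two commuting variables. In that case it is determined by $\lambda$.

\begin{lemma}\label{lem:halfplane}
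Let $R$ be homogeneous and ad-nilpotent.
\begin{enumerate}
\item If $\lambda_i\geq0$ on $\Pi(R)$, then $R$ commutes with $u_i$. If $\lambda_i\leq0$ on $\Pi(R)$, then $R$ commutes with $v_i$.
\item The vertices of $\Pi(R)$ lie on $\partial D$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\lambda_i\geq0$ then $u_i$ divides $\partial R/\partial v_i=\{R,u_i\}$, which is therefore zero. The other case is symmetric. For (2), apply (1) with $i=1,2$ to the part of $R$ at a vertex.
\end{proof}

If $\Pi(R)$ is a segment we regard it as its own edge.

\begin{theorem}\label{thm:edges}
Let $R$ be homogeneous and ad-nilpotent. Let $E$ be its part along an edge which is not contained in $\partial D$. Then one of the following holds.
\begin{enumerate}
\item There are $c\in k$ and a root $\mu$ parallel to the edge such that $\exp(c\ad\mu)E$ is a monomial.
\item Up to a scalar $E=x^b(x^ay+cz^r)^n$ with $c\neq0$, $b\geq 0$, $a,n\geq1$ and $r\geq2$. Here $\{y,z\}=\{u_j,v_j\}$ and $x$ is one of the other two variables.
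\end{enumerate}
\end{theorem}
\begin{proof}
See Appendix \ref{sec:edges}.
\end{proof}

In case (2) we speak of a \emph{Nagata edge of type $(x,y)$}. The type is determined by the endpoints. Case (2) occurs exactly when $E$ has an irreducible factor without linear term, and this property is invariant under $G$.

\section{Chains of small height}
\label{sec:chains}

Fix a coordinate $P\in A$. The \emph{height} of $\nu=\nu_{\fa,w}$ is
\[ h_\fa(w)=\nu(P)+\tfrac1{10}\,|w-(1,1)|^2. \]
It depends only on $\nu$, and $h_\fa$ extends to a strictly convex function on $\mathbb{R}^2$.

From now on $\eps$ denotes a small positive \emph{irrational} number, and $\Omega_\eps=[\eps,2-\eps]^2$. Let $h_\eps(\fa)$ be the minimum of $h_\fa$ on $\Omega_\eps$. It is attained at a unique point. Let $h_\eps(\fa,\fb)$ be the least height of a degree function with $w\in\Omega_\eps$ which is carried by both $\fa$ and $\fb$.

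A \emph{chain} is a sequence of tame frames $\fa_0,\ldots,\fa_n$ in which consecutive frames carry a common degree function. We call $h_\eps(\fa_i,\fa_{i+1})$ the height of the $i$-th \emph{link}. Any two tame frames are joined by a chain. Indeed linear maps preserve the degree function with $w=(1,1)$, and a shear preserves the one with $w=(\alpha,\alpha)$ for $\alpha$ small.

\begin{theorem}\label{thm:chains}
Any two tame frames $\fa,\fb$ are joined by a chain with the following property. For all sufficiently small $\eps$, each link has height less than $1$ or height at most $\max(h_\eps(\fa),h_\eps(\fb))$.
\end{theorem}

Let $w$ be normalized and let $R$ be homogeneous. Put
\[ o=\tfrac15(1-\alpha,1-\beta). \]
We say that $\xi$ \emph{descends} for $R$ if $\pair{\xi}{\lambda}<\pair{\xi}{o}$ for all $\lambda\in\Pi(R)$. If $R$ is the leading form of $P$ in $\fa$, this says that $h_\fa$ has negative derivative at $w$ in the direction $\xi$. The descending directions form a convex cone, which is nonempty if and only if $o\notin\Pi(R)$.

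\begin{definition}
A \emph{move} replaces $R$ by $gR$, where $g$ is a relabelling in $G$, or $g\in G(\xi)$ for some $\xi$ which descends for $R$.
\end{definition}

In the second case $\xi$ also descends for $gR$, so moves can be reversed. Theorem \ref{thm:chains} is deduced from the following two propositions, which we prove in \S\ref{sec:descending}. In both, $R$ is homogeneous and ad-nilpotent of weight $d\geq4/5$, and $g\in G$.

\begin{proposition}\label{prp:interior}
If $R$ and $gR$ have descending directions, then $g$ is the composition of a sequence of moves starting at $R$.
\end{proposition}

\begin{proposition}\label{prp:boundary}
Let $B$ bound the total degrees of $R$ and of the components of $g$. Assume that $\alpha=\eps$ is sufficiently small in terms of $B$, and that $R$ and $gR$ have descending directions pointing into $\Omega_\eps$. Then $g\in sG(\zeta)$ for a relabelling $s\in G$ and a direction $\zeta$ which points into $\Omega_\eps$ and descends for $R$.
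\end{proposition}

We also need to know that removing peaks comes to an end. Let $h_R(w')$ be the sum of the $w'$-degree of $R$ and $|w'-(1,1)|^2/10$. Consider all normalized $w$ and all nonzero $w$-homogeneous $R$ such that no descending direction is nonpositive on every root. Let $V$ be the set of the resulting numbers $h_R(w)$.

\begin{lemma}\label{lem:wellordered}
The set $V$ is well ordered.
\end{lemma}
\begin{proof}
Suppose that $t_n=h_{R_n}(w_n)\in V$ is strictly decreasing. We may assume $w_n\to w_\infty\in[0,1]^2$. Let $M$ be a root for $w_n$ or a monomial of $R_n$. The variables of positive $w_\infty$-weight have bounded exponents in $M$. Hence the $w_\infty$-weight of $M$ lies in a fixed finite set, and it exceeds the $w_n$-weight by at most $o(1)$, uniformly in $M$.

For large $n$ all roots for $w_n$ therefore have $w_\infty$-weight at most $2$. So $w_\infty-w_n$ is nonpositive on every root, and it does not descend. By convexity
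\[ t_n\leq h_{R_n}(w_\infty)\leq t_n+o(1). \]
The middle term takes finitely many values. Thus $t_n\leq\lim t_n$ for infinitely many $n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chains}]
Assign to a link of height $t$ the order type of $V\cap[0,t]$. A chain from $\fa$ to $\fb$, together with a small $\eps$, then gives a finite multiset of ordinals. Such multisets are well ordered by comparing their decreasing enumerations lexicographically. Choose the chain and $\eps$ such that the multiset is minimal. It remains minimal when $\eps$ is decreased. Let $B$ bound the total degrees of $P$ and of all members of the frames of this chain, each expanded in any of these frames. Take any smaller $\eps$ to which Proposition \ref{prp:boundary} applies.

Suppose the largest height $t$ of a link satisfies $t\geq1$ and $t>\max(h_\eps(\fa),h_\eps(\fb))$. Let $\nu$ realize the height of such a link. If one of its two frames has $h_\eps=t$, then that frame is not an end of the chain and $\nu$ is its unique minimizer. So its other link is also realized by $\nu$. Continuing in both directions we find $i<j$ with the following properties:
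\begin{itemize}
\item all links between $\fa_i$ and $\fa_j$ have height $t$;
\item $\fa_i$ and $\fa_j$ carry $\nu$;
\item $h_\eps(\fa_i)<t$ and $h_\eps(\fa_j)<t$.
\end{itemize}
Normalize $w$, let $g$ be the transition from $\fa_i$ to $\fa_j$, and let $R$ be the leading form of $P$ in $\fa_i$. Its weight is at least $t-1/5\geq 4/5$. By convexity $R$ and $gR$ have descending directions pointing into $\Omega_\eps$.

Assume first that $\alpha=\eps$ or $t\notin V$. By Proposition \ref{prp:boundary}, respectively the definition of $V$, we have $g\in sG(\zeta)$ with $\zeta$ descending and pointing into $\Omega_\eps$. Lemma \ref{lem:share} gives $h_\eps(\fa_i,\fa_j)<t$. In particular $j\geq i+2$, and deleting the frames in between lowers the multiset.

Now assume $\alpha>\eps$ and $t\in V$. Lift the moves of Proposition \ref{prp:interior} to tame frames. By Lemma \ref{lem:share} they join $\fa_i$ to $\fa_j$ by links of height less than $t$. As $t\in V$, these links have smaller ordinals than those they replace. Again the multiset drops, contradicting minimality.
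\end{proof}

\section{Descending directions}
\label{sec:descending}

We keep the notation of Propositions \ref{prp:interior} and \ref{prp:boundary} and put $R'=gR$. Since $o_1,o_2\geq0$ and $\alpha o_1+\beta o_2\leq1/10<d$, the point $o$ lies in the interior of $D$.

\subsection{Peaks in the interior (Proof of Proposition \ref{prp:interior})}
We may apply moves to $R$ and to $R'$, changing $g$ accordingly. The aim is to reach $g=1$.

\medskip
\noindent\emph{Step 1) Reducing $R$ and $R'$.}
Suppose $\Pi(R)$ is not contained in a side of $D$. Its vertices lie on $\partial D$, so it has an edge which cuts $D$ into two parts and separates $\Pi(R)$ from $o$. The normal $\xi$ to this edge which points towards $o$ descends. In case (1) of Theorem \ref{thm:edges} we apply $\exp(c\ad\mu)\in G(\xi)$. The new polygon lies in the same part of $D$ and misses an endpoint of the edge. That part contains finitely many lattice points, so after finitely many moves one of the following holds.
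\begin{itemize}
\item $\Pi(R)$ lies in a side of $D$, that is, $R$ is a polynomial in two commuting variables. We choose the pair with as many $u_i$ as possible, and let $\xi$ be the inner normal of that side.
\item The edge separating $\Pi(R)$ from $o$ is a Nagata edge. We let $\xi$ be its normal, given by $\pair{\xi}{x}=-r-1$ and $\pair{\xi}{y}=a$.
\end{itemize}
In the second case $\xi\leq-ar$ on the edge, whereas $\pair{\xi}{o}\geq-(a+r+1)/5>-ar$. So $\xi$ descends, and $\Pi(R)$ lies in the triangle spanned by the edge and the vertex $x$ of $D$. By Lemma \ref{lem:halfplane}, $R$ commutes with $x$.

If $\alpha=\beta<1$ and $R$ is a power of a linear form in $v_1,v_2$, we make one more move, in $G((1,1))\supset L$, to turn it into a power of a variable. We then call $R$ \emph{reduced}. Relabellings in $G$ and elements of $G(\xi)$ keep $R$ reduced. The latter preserve the chosen side, or the type of the Nagata edge. We reduce $R'$ too, and call its direction $\xi'$.

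\medskip
\noindent\emph{Step 2) Passing to $U$.}
By \eqref{eq:bruhat}, moves in $L(\xi)$ and $L(\xi')$ and a relabelling achieve $g\in U$. If $\alpha=1$ then $U$ is trivial, so assume $\alpha<1$. We choose $\xi$ and $\xi'$ anew as in Step 1.

Call a reduced $R$ \emph{heavy} if it lies in $k[v_1,v_2]$ and involves both variables, or if its Nagata edge has $x\in\{v_1,v_2\}$. Otherwise call it \emph{light}. A light $R$ commutes with $u_1$ or $u_2$. We claim that a heavy $R$ satisfies:
\begin{equation}\label{eq:heavy}
R\text{ commutes with no nonconstant element of }k[u_1,u_2].
\end{equation}
Otherwise $\ini_\xi R$ also commutes with such an element. It is then a polynomial over $k(u_1,u_2)$ in a single linear form in $v_1,v_2$, and so are its factors. For $R\in k[v_1,v_2]$ this was excluded in Step 1. It is also false for $v_i^av_j+cu_j^r$ and for $v_i^au_j+cv_j^r$, because $a\geq1$ and $r\geq2$. This proves the claim.

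Since $U$ preserves $k[u_1,u_2]$, either $R$ and $R'$ are both light or they are both heavy.

\medskip
\noindent\emph{Step 3) The light case.}
We divide the light polynomials into four classes, and list the roots of $U$ on which $\xi$ is positive.
\begin{enumerate}[(a)]
\item $R\in k[u_1,u_2]$ with $\xi=(-\alpha,-\beta)$, or type $(u_1,v_2)$ with $\xi=(-r-1,-a)$. There are no positive roots. For $\tau$ in the second case, use $a\alpha=(r+1)\beta-2$.
\item Type $(u_2,v_1)$ with $\xi=(-a,-r-1)$. Only $\tau$ can be positive.
\item $R\in k[u_1,v_2]\setminus k[u_1]$ with $\xi=(-\alpha,2-\beta)$, or type $(u_1,u_2)$ with $\xi=(-r-1,a)$. The value of $\xi$ on a root $u_1^iu_2^j$ is $2(j-1)$, respectively $2(rj-r-1)/\alpha$. The positive roots are those with $j\geq2$.
\item The same as (c) with the indices exchanged. The positive roots are the $u_1^iu_2^j$ with $i\geq2$, and $\tau$.
\end{enumerate}
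Moves in $U(\xi)$ and $U(\xi')$ preserve these classes, so by \eqref{eq:bruhat} we may assume $g\in U_0$. Suppose $g\neq1$.

If $g$ involves $\tau$, then $R$ and $R'$ are of class (b) or (d). Both involve $v_1$ but not $v_2$. For $\eta=(-\alpha,-\beta)$ the form $\ini_\eta R$ is the part of highest degree in $v_1,v_2$. By Lemma \ref{lem:halfplane} it is a multiple of $u_2^bv_1^n$ with $n>0$. Then $\ini_\eta R'=\exp(c\ad\tau)\ini_\eta R$ with $c\neq 0$. This involves $v_2$, which is impossible.

So $g=\exp(\ad F)$ with $0\neq F\in k[u_1,u_2]$, and $R,R'$ are of class (c) or (d). Suppose one of them, say $R$, is of class (c). Let $\mu=u_1^iu_2^j$ be the monomial of $F$ with the largest $j$. The direction $\eta=(-j,i)$ vanishes on $\mu$ and is negative on the other monomials of $F$.

Since $j\geq2$, the function $\eta$ increases strictly along the side of $D$ from $u_1$ to $v_2$. If there is a Nagata edge, $\eta$ increases strictly along it towards that side, because $aj-(r+1)i=\pair{\xi}{\mu}>0$. Hence, up to a scalar,
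\[ \ini_\eta R=u_1^bv_2^n,\qquad \ini_\eta R'=u_1^b(v_2+cu_1^iu_2^{j-1})^n\qquad(n>0,\ c\neq0). \]
Thus $R'$ involves $v_2$ and is of class (c). But then $\ini_\eta R'$ is a monomial by the same argument, a contradiction. This argument did not use $\alpha\leq\beta$. Exchanging the indices, it also excludes that both are of class (d).

\medskip
\noindent\emph{Step 4) The heavy case.}
Here $R$ commutes with some $v_l$ and $R'$ with some $v_{l'}$. If $\beta=1$ and $2\in\{l,l'\}$, apply to both $R$ and $R'$ the relabelling which exchanges $u_2$ and $v_2$. This leads to the light case.

Otherwise $o_l,o_{l'}>0$, so the basis vectors $\xi=e_l$ and $\xi'=e_{l'}$ descend. By \eqref{eq:bruhat} we may assume $g\in U_0$ for these directions. The moves used preserve \eqref{eq:heavy} and the inequalities $\lambda_l\leq0$ on $\Pi(R)$ and $\lambda_{l'}\leq0$ on $\Pi(R')$. Hence the Poisson algebra $K=\ker\ad R$ contains $v_l$ and $g^{-1}v_{l'}$. In particular it is stable under $\partial_l=\partial/\partial u_l$. Suppose $g\neq1$.

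If $g$ does not involve $\tau$ then $g=\exp(\ad F)$. The monomials of $F$ have degree at least $3$ and are divisible by $u_l$ and by $u_{l'}$. So $K$ contains $\partial_lF$ if $l=l'$, and it contains $\partial_1\partial_2F$ if $l\neq l'$. Either contradicts \eqref{eq:heavy}.

If $g$ involves $\tau$ then $l=l'=1$, and $g^{-1}v_1-v_1\in cu_1^{m-1}v_2+k[u_1,u_2]$ with $c\neq0$. Applying $\partial_1^{m-2}$ gives a homogeneous $f\in K$ which lies in $u_1v_2+k[u_1,u_2]$. The element $\partial_1^2f$ has weight $2-\alpha-\beta>0$, so it vanishes by \eqref{eq:heavy}. Thus
\[ f=u_1(v_2+p(u_2))+q(u_2). \]
Next $\{\partial_1f,f\}=q'(u_2)$ has weight $2+\alpha-2\beta>0$, so it vanishes too. Then $q=0$ and $u_1$ divides $f$. Hence $u_1\in K$, contradicting \eqref{eq:heavy}. \qed

\subsection{Peaks on the boundary (Proof of Proposition \ref{prp:boundary})}
Let $\xi$ and $\xi'$ be the given directions for $R$ and $R'$. Two roots with non-proportional $\lambda$ would force $w$ to be rational, whereas $\alpha=\eps$. If there are no roots then $G=T$ and we are done. Two cases remain.

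First suppose $G=L$ has one pair of opposite roots. Write $g=p'sp$ as in \eqref{eq:bruhat}. Both $\xi$ and $\xi''=s^{-1}\xi'$ point into $\Omega_\eps$ and descend for $pR$. If they have the same nonzero sign on a root, then $G(\xi)=G(\xi'')$ and $g\in sG(\xi)$. Otherwise some $\zeta$ on the segment between them vanishes on the roots. Then $G(\zeta)=G$, and $\zeta$ descends for $R$.

Now suppose there is a single root $\mu$, which belongs to $U$. Then $\eps<\beta<1$, and pointing into $\Omega_\eps$ means having nonnegative first coordinate. We may assume that $g\notin T$ and that $\xi,\xi'$ are positive on $\mu$. By Proposition \ref{prp:interior} some direction descending for $R$ is nonpositive on $\mu$. By convexity there is one, say $\zeta$, which vanishes on $\mu$. Then $G(\zeta)=G$ and $\zeta$ descends for $R'$ as well. It remains to exclude $\zeta_1<0$.

If $\zeta_1<0$, the segments from $\zeta$ to $\xi$ and to $\xi'$ meet the second coordinate axis in directions which are positive on $\mu$. So one of $\pm e_2$ is positive on $\mu$ and descends for both $R$ and $R'$.

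If $\mu=\tau$ this direction is $-e_2$. Then $\lambda_2>0$ on both polygons, so $R$ commutes with $u_2$ and with $g^{-1}u_2$. Hence it commutes with $u_1$. Thus $R\in k[u_1,u_2]$ and $d\leq Bm\eps\leq B^2\eps$.

If $\mu=u_1^iu_2^j$ the direction is $e_2$. As $i\eps+j\beta=2$ with $i$ bounded, we have $j\geq2$. Since $o_2<1$ we get $\lambda_2\leq0$ on both polygons. So $R$ commutes with $v_2$ and with $u_1^iu_2^{j-1}$, and therefore $R\in k[u_1,v_1]$. As $\eps$ is irrational, $R$ is a monomial, hence a power of $u_1$ or of $v_1$. It is not a power of $v_1$: for $i>0$ it commutes with $u_1$, and for $i=0$ the direction $-e_1$ descends. Thus $d\leq B\eps$.

For small $\eps$ both bounds contradict $d\geq4/5$. \qed

\section{Tame coordinates and tame automorphisms}
\label{sec:applications}

\subsection{Terminal frames}
Let $P$ be a coordinate and $\fa$ a tame frame. Let $\nu_\eps$ be the degree function realizing $h_\eps(\fa)$. We call $\fa$ \emph{terminal} if for all small $\eps$ we have $h_\eps(\fa)\geq1$ and no tame frame carrying $\nu_\eps$ has smaller $h_\eps$. In terms of the leading form $R$ of $P$ at $\nu_\eps$, the last condition says that no $gR$ with $g\in G$ has a descending direction pointing into $\Omega_\eps$.

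\begin{proposition}\label{prp:terminal}
If $P$ has a terminal frame, then $P$ is not a tame coordinate.
\end{proposition}
\begin{proof}
Suppose $P$ is the first member of a tame frame $\fb$. Taking $w=(\eps,1)$ shows $h_\eps(\fb)<1$. Theorem \ref{thm:chains} joins the terminal frame $\fa$ to $\fb$ by links of height at most $h_\eps(\fa)$. The first link must be realized by $\nu_\eps$. The second frame therefore has the same minimum as $\fa$, attained at $\nu_\eps$. By induction so does $\fb$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:nagata}
Neither $\sigma(u_2)$ nor $\sigma(v_2)$ is a tame coordinate.
\end{theorem}
\begin{proof}
Take the standard frame and $w=(\eps,(2+\eps)/3)$. Then $\Delta$ is homogeneous, and the leading forms are $u_1\Delta$ and $-u_1\Delta^2$. Either polygon contains a point $(\lambda_1,o_2)$ with $\lambda_1\geq1>o_1$. So no $\xi$ with $\xi_1\geq0$ descends, and $w$ is the minimizer. The height exceeds $1$.

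Since $\eps$ is irrational, a root $u_1^iu_2^j$ would need $j=3$ and $i=-1$, and $\beta/\alpha$ is not an integer. Hence $G=T$ and the standard frame is terminal.
\end{proof}

\subsection{Automorphisms fixing a generator}
Take $P=u_1$. Call a subalgebra of $C$ \emph{good} if it is a $\Gamma$-translate of $k[u_1,u_2]$. The group $\Gamma$ contains $\SL_2(k[u_1])$, which is generated by elementary matrices.

\begin{lemma}\label{lem:good}
Let $y,z\in C$ satisfy $(\ad z)(y)=1$ and let $k[P,y]$ be good. Then $(y,z)$ is a $\Gamma$-translate of $(u_2,v_2)$. In particular $k[P,z]$ is good.
\end{lemma}
\begin{proof}
We may assume $k[P,y]=k[P,u_2]$, so that $y=cu_2+f(P)$ with $c\in k^*$. Then $z-c^{-1}v_2$ commutes with $u_1$ and $u_2$, so it lies in $k[u_1,u_2]$.
\end{proof}

A \emph{plane} of a frame is a subalgebra generated by two commuting members. If $h_\eps(\fa)<1$ then some plane of $\fa$ contains $P$, because $P$ involves only members of weight less than $1$.

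\begin{lemma}\label{lem:planes}
If $\fa$ is tame and $h_\eps(\fa)<1$, then every plane of $\fa$ containing $P$ is good.
\end{lemma}
\begin{proof}
First suppose $P$ is a polynomial in one member of a frame. This polynomial has degree one, since $P$ is not a product of two non-scalars. The conjugate pair not containing that member then lies in $C$. This situation occurs whenever two planes of a frame contain $P$. So by Lemma \ref{lem:good}, if one plane of a frame is good, then all its planes containing $P$ are good.

By Theorem \ref{thm:chains}, after decreasing $\eps$, the standard frame is joined to $\fa$ by links of height less than $1$. It suffices to pass the existence of a good plane across such a link. Let $\nu$ be its degree function, with $w$ normalized.

If $\beta<1$, the elements of degree less than $1$ generate a plane of both frames, and it contains $P$. If $\beta=1$, then $P$ is an affine function of the first member of either frame. The elements of degree at most $1$ are then spanned by powers of $P$ and by the second pair of either frame. So the two second pairs differ by an element of $\SL_2(k)$ and by adding polynomials in $P$. Now apply Lemma \ref{lem:good}.
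\end{proof}

\begin{theorem}\label{thm:stabilizer}
An automorphism $\phi$ of $A$ with $\phi(u_1)=u_1$ is tame if and only if $\phi|_C\in\Gamma$.
\end{theorem}
\begin{proof}
If $\phi$ is tame, then $k[u_1,\phi(u_2)]$ is good by Lemma \ref{lem:planes}. So $\phi|_C\in\Gamma$ by Lemma \ref{lem:good}.

Conversely, the generators of $\Gamma$ extend to the tame automorphisms $\exp(\ad F)$ with $F$ in $k[u_1,u_2]$ or $k[u_1,v_2]$. So we may assume that $\phi$ is the identity on $C$. Then $\phi(v_1)-v_1$ commutes with $C$ and lies in $k[u_1]$. Hence $\phi$ is a shear.
\end{proof}

\subsection{The algorithm}

\begin{theorem}\label{thm:algorithm}
If $k$ is computable, then tameness of coordinates and tameness of automorphisms of $A$ are decidable.
\end{theorem}
\begin{proof}
\emph{Step 1) Descent.} Let $P$ be a coordinate and $\fa$ a tame frame, initially the standard one. The function $h_\fa$ is a maximum of finitely many rational affine functions plus a fixed quadratic. So for small $\eps$ its minimizer on $\Omega_\eps$ has the form $w_0+\eps w_1$ with computable $w_0,w_1\in\mathbb{Q}^2$. We relabel so that it is normalized, and write
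\[ h_\eps(\fa)=c_0+c_1\eps+c_2\eps^2,\qquad c_2=|w_1|^2/10. \]
The leading form $R$ and the group $G$ do not depend on the small irrational $\eps$.

If $h_\eps(\fa)<1$ for small $\eps$, go to Step 3. Otherwise determine, by elimination, the finitely many supports of the polynomials $gR$ with $g\in G$. If none has a descending direction pointing into $\Omega_\eps$ for small $\eps$, then $\fa$ is terminal and $P$ is not tame. If one does, lift $g$. This gives a tame frame whose triple $(c_0,c_1,c_2)$ is lexicographically smaller, and we repeat the step with it.

\medskip
\noindent\emph{Step 2) Termination.} Suppose Step 1 repeats forever. The number $c_0$ is the minimum of $h_\fa$ on $[0,2]^2$, attained at $w_0$. Pass to a subsequence with $w_0\to w_\infty$. As in Lemma \ref{lem:wellordered} we get $c_0\leq h_\fa(w_\infty)\leq c_0+o(1)$, and the middle term takes finitely many values. So $c_0$ is eventually constant.

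Consecutive functions $h_\fa$ agree at the earlier point $w_0$, so by strict convexity $w_0$ is eventually constant as well. It has first coordinate $0$, since otherwise $c_1=c_2=0$. Thus $w_1=(1,\rho)$ for some $\rho$, and
\[ c_1=\max_\lambda\,\bigl(\lambda_1-o_1+\rho(\lambda_2-o_2)\bigr). \]
Here $o$ is taken at $w_0$, and $\lambda$ runs through the monomials of $P$ of maximal $w_0$-weight. Both $\lambda_1$ and $\lambda_2$ are bounded below independently of the frame.

The number $\rho$ minimizes $(c_1,c_2)$ lexicographically, subject to $\rho\geq1$ if $w_0=(0,0)$. So either $\rho\in\{0,1\}$, or the maximum is attained at points $\lambda,\lambda'$ with $\lambda_2\geq o_2\geq\lambda_2'$ and $\lambda_2\neq\lambda_2'$. In both cases $c_1$ is bounded below.

In the second case $\lambda_2$ is bounded above. This is clear if the second coordinate of $w_0$ is positive. If $w_0=(0,0)$ it follows from $\rho\geq1$ and the fact that $c_1$ does not increase. Hence $\rho=(\lambda_1'-\lambda_1)/(\lambda_2-\lambda_2')$ has bounded denominator. So $c_1$ and $c_2$ are rational numbers which have bounded denominators and are bounded below. The pair cannot decrease forever.

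\medskip
\noindent\emph{Step 3) Coordinates.} Now $P$ lies in a plane $k[x,y]$ of $\fa$. If $P$ is tame, then Lemma \ref{lem:planes}, transported by a tame automorphism, shows that $P$ is a variable of $k[x,y]$. The converse holds because affine and elementary automorphisms of a plane extend to tame automorphisms of $A$, and these generate all automorphisms of the plane \cite{Jung}. Whether a polynomial in two variables is a variable is decidable \cite[Chapter 5]{vdE}.

\medskip
\noindent\emph{Step 4) Automorphisms.} Given $\phi$, test $\phi(u_1)$. If it is not tame, neither is $\phi$. Otherwise the steps above produce a tame $\psi$ with $\psi(u_1)=\phi(u_1)$. By Theorem \ref{thm:stabilizer} it remains to decide whether $\psi^{-1}\phi|_C\in\Gamma$.

For $A=S$ this asks whether a plane automorphism of Jacobian $1$ is tame over $k[u_1]$. That is decided by degree reduction \cite{Furter}, \cite[\S 5.1]{vdE}. For the Weyl algebra, write the automorphism as a product of elementary ones over $k(u_1)$ \cite{Dixmier}. These satisfy the same relations as their commutative counterparts \cite{ML}, so we can apply the commutative test to the same product.
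\end{proof}

\appendix

\section{Edges of Newton polygons (Proof of Theorem \ref{thm:edges})}
\label{sec:edges}

The polynomial $E$ is ad-nilpotent, and we put $\delta=\ad E$. The endpoints of the edge lie on $\partial D$ but not on a common side. In this appendix we relabel freely, so $w=(\alpha_1,\alpha_2)$ need not be normalized. We start with a known fact in two variables (compare \cite{Dixmier,Rentschler}).

\begin{lemma}\label{lem:plane}
Let $K$ be an algebraically closed field of characteristic zero and $\{z,y\}=\pm1$. Let $f\in K[y,z]$ be nonconstant, ad-nilpotent and homogeneous for positive weights, and suppose that it contains powers of both $y$ and $z$. Then, up to a scalar and exchanging $y$ and $z$, we have $f=(y+cz^r)^n$.
\end{lemma}
\begin{proof}
Up to a scalar $f=\prod(y^s+c_iz^r)$ with $c_i\neq0$. All factors commute with $f$, while $y$ and $z$ do not. So the $c_i$ are equal. If $r,s\geq2$, then $z\mid\{f,y\}$ and $y\mid\{f,z\}$, which is impossible.
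\end{proof}

\subsection{Edges in a coordinate half-plane}
Suppose the edge lies in a closed coordinate half-plane. By Lemma \ref{lem:halfplane} we have $E\in k[x,y,z]$, where $y,z$ is a conjugate pair. The exponents of $E$ lie on a line in $\mathbb{Z}^3$. One endpoint involves $y$ but not $z$, and the other involves $z$ but not $y$. Lemma \ref{lem:plane} over the algebraic closure of $k(x)$ shows that, up to a scalar,
\[ E=x^b(x^ay+cx^{a'}z^r)^n\qquad\text{with } aa'=0. \]
If $a=0$ we are in case (1) with the root $x^{a'}z^{r+1}$. If $a'=0$ and $r=1$ we are in case (1) with the root $x^ay^2$. Otherwise we are in case (2).

\subsection{Edges between opposite quadrants}
In the remaining case we may assume that the endpoints are
\[ M=u_1^{a_1}u_2^{a_2}\quad\text{and}\quad M'=v_1^{b_1}v_2^{b_2},\qquad a_i,b_i>0. \]
Put
\[ \mu_i=\frac{a_i+b_i}{b_1+b_2},\qquad \mu_i'=\frac{a_i+b_i}{a_1+a_2}=\frac{\mu_i}{\mu_1+\mu_2-1}. \]
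Since $M$ and $M'$ have the same weight, $\alpha_1\mu_1+\alpha_2\mu_2=2$. A monomial of $E$ of degree $l$ in $v_1,v_2$ has $\lambda=(a_1,a_2)-l(\mu_1,\mu_2)$.

\begin{lemma}\label{lem:integral}
At least one of $(\mu_1,\mu_2)$ and $(\mu_1',\mu_2')$ is integral.
\end{lemma}

This lemma implies the theorem. By symmetry assume that $(\mu_1,\mu_2)$ is integral. Then $\mu=u_1^{\mu_1}u_2^{\mu_2}$ is a root parallel to the edge. The coefficient of $M$ in $\exp(c\ad\mu)E$ is a polynomial in $c$ of degree $b_1+b_2$, so it vanishes for some $c$. By Lemma \ref{lem:halfplane} the only vertex left is $M'$, and we are in case (1).

\begin{proof}[Proof of Lemma \ref{lem:integral}]
Let $J=\mu_2u_1v_1-\mu_1u_2v_2$. As the edge is parallel to $(\mu_1,\mu_2)$, we have $\delta J=\kappa E$ for a constant $\kappa$. On the quadric $Q=\{J=0\}$ put $z=u_1v_1/\mu_1=u_2v_2/\mu_2$.

\medskip
\noindent\emph{The case $\kappa=0$.}
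Here $(a_1,a_2)=t(n_1,n_2)$ and $(b_1,b_2)=s(n_1,n_2)$ with $n_1,n_2$ coprime. Put $n=n_1+n_2$. The centralizer of $J$, taken modulo $J$, is generated by $z$, $X=u_1^{n_1}u_2^{n_2}$ and $X'=v_1^{n_1}v_2^{n_2}$. The only relation says that $XX'$ is a nonzero multiple of $z^n$, and $\{z,X\}$ is a nonzero multiple of $X$. Up to scaling the bracket, this is the Poisson subalgebra $k[p^n,pq,q^n]$ of $k[p,q]$, with $X=p^n$ and $z=pq$.

The image $\bar E$ of $E$ is homogeneous and contains $p^{nt}$ and $q^{ns}$. In characteristic zero, a derivation of a domain which is locally nilpotent on a subring over which the domain is integral is locally nilpotent \cite{Vasconcelos}. So $\bar E$ is ad-nilpotent in $k[p,q]$. By Lemma \ref{lem:plane} and symmetry, we may assume that $\bar E$ is a multiple of $(q+cp^r)^{ns}$. Then $t=rs$, and the term $q^{ns-1}p^r$ forces $n\mid r+1$. Hence $\mu_i=(r+1)n_i/n$ is an integer.

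\medskip
\noindent\emph{The case $\kappa\neq0$.}
Let $N$ be the common denominator of $\mu_1,\mu_2$ and let $N'=N(\mu_1+\mu_2-1)$, a positive integer. Since $\mu_i'=N\mu_i/N'$, it suffices to show that $N=1$ or $N'=1$. Suppose $N,N'\geq2$. We will construct a rational function of positive weight on $\mathbb{A}^4$ which has no zeros.

We have $\delta(J/(\kappa E))=1$. So the flow of $\delta$ gives an isomorphism
\[ \mathbb{A}^4\setminus\{E=0\}\cong Y\times\mathbb{A}^1,\qquad Y=Q\setminus\{E=0\}. \]
The projection to $Y$ respects weights. Let $Z$ and $\Phi$ be the pullbacks of $z$ and of
\[ \varphi=z^Nu_1^{-N\mu_1}u_2^{-N\mu_2}. \]
They have weights $2$ and $0$.

The locus $z=0$ in $Q$ consists of four planes. The polynomial $E$ vanishes on $u_1=v_2=0$ and on $u_2=v_1=0$, so $Y$ meets only the other two. Along $v_1=v_2=0$ the orders of $(z,\varphi)$ are $(1,N)$. Along $u_1=u_2=0$ they are $(1,-N')$. Moreover $E|_Q=M\cdot f(\varphi)$ for a nonconstant polynomial $f$ with $f(0)\neq0$. Choose a root $c$ of $f$. Then $\varphi-c$ has no zeros on $Y$.

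To find the orders along $\{E=0\}$ we use the forms
\[ \theta=\tfrac12\sum_i\bigl(\alpha_iu_i\,dv_i-(2-\alpha_i)v_i\,du_i\bigr),\qquad
\vartheta=\theta+\frac{\wt E}{2\kappa}\,dJ-\frac{J}{\kappa}\,\frac{dE}{E}. \]
We have $d\theta=\sum du_i\wedge dv_i$, so $\iota_\delta d\theta=dE$. Euler's identity gives $\iota_\delta\theta=-\frac12(\wt E)E$. It follows that $\iota_\delta\vartheta=0$ and $\iota_\delta d\vartheta=0$. Hence $\vartheta$ is the pullback of its restriction to $Y$. That restriction is $dz-z\sum\mu_i\,du_i/u_i$, and so
\begin{equation}\label{eq:form}
\vartheta=\frac{Z}{N}\,\frac{d\Phi}{\Phi}.
\end{equation}

Let $\Sigma$ be a component of $\{E=0\}$. The polynomial $J$ is irreducible and does not divide $E$. So $\vartheta$ has a pole of order exactly one along $\Sigma$. If $\ord_\Sigma\Phi\neq0$, then \eqref{eq:form} gives $\ord_\Sigma Z=0$. If $\ord_\Sigma\Phi=0$, then $d\Phi$ has order at least $\ord_\Sigma(\Phi-c)-1$, so \eqref{eq:form} gives $\ord_\Sigma Z\leq-\ord_\Sigma(\Phi-c)$.

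Now consider
\[ \Psi=Z^N(\Phi-c)^N\Phi^{-1}. \]
We bound its order along each prime divisor of $\mathbb{A}^4$.
\begin{itemize}
\item Along $\Sigma$ the order is $-\ord_\Sigma\Phi$ if $\ord_\Sigma\Phi>0$, it is $(N-1)\ord_\Sigma\Phi$ if $\ord_\Sigma\Phi<0$, and it is at most $0$ if $\ord_\Sigma\Phi=0$.
\item Along the divisor over $v_1=v_2=0$ the order is $N-N=0$.
\item Along the divisor over $u_1=u_2=0$ the order is $N+N'-NN'\leq0$.
\item Along all other prime divisors the order is $0$.
\end{itemize}
So $\Psi^{-1}$ is a nonzero polynomial of weight $-2N$, which is absurd.
\end{proof}

\end{document}
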